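\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\phi}{\varphi}

\title[Formation, evaporation and survival of Dirac masses]{Dirac masses form in finite time, then evaporate or survive, in Keller--Segel type equations with fast diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the aggregation-diffusion equation with diffusion exponent $0<q<1$ and attractive potential $|x|^\lambda/\lambda$ in dimension $N\geq2$, without symmetry assumptions. We construct global solutions with measure data for all $0<\lambda<2$, and for $\lambda\geq2$ whenever the free energy is bounded below. In this range, smooth data can produce a Dirac mass in finite time if and only if $q<1-\lambda/N$. Its fate is then decided by a second sharp exponent, $q_*=(N-2)/(N+\lambda-2)$. For $q\geq q_*$ all solutions are bounded again after a universal time, whereas for $q<q_*$ the mass of the largest atom never decreases. At large times every solution splits into at most one Dirac mass and a dispersing part. The latter approaches a Barenblatt solution for $q>1-2/N$ and vanishes for $q<1-2/N$.
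\end{abstract}

\maketitle

\section{Introduction}

The equation
\begin{equation}\label{FP}
\partial_t\rho=\Delta\rho^q+\nabla\cdot(\rho\,\nabla W_\lambda*\rho),\qquad W_\lambda(x)=|x|^\lambda/\lambda,
\end{equation}
describes a population in $\R^N$ whose members diffuse and attract each other. The classical Keller--Segel model corresponds to $q=1$ and the Newtonian potential. We consider fast diffusion, $0<q<1$, with $\lambda>0$ and $N\geq2$. The diffusivity $q\rho^{q-1}$ is then small where the density is large, which leaves room for Dirac masses.

Dirac masses are known to occur at equilibrium. Carrillo, Delgadino, Dolbeault, Frank and Hoffmann~\cite{CDDFH} proved that the free energy
$$-\frac1{1-q}\int\mu_{\rm ac}^q\,\rd x+\frac1{2\lambda}\iint|x-y|^\lambda\,\rd\mu(x)\,\rd\mu(y)$$
is bounded below on probability measures exactly when $q>N/(N+\lambda)$. Here $\mu_{\rm ac}$ is the density of the absolutely continuous part of $\mu$. Carrillo, Delgadino, Frank and Lewin~\cite{CDFL} then showed that the minimizer has an atom for $\lambda=4$, $N\geq6$ and an explicit range of $q$. They asked how to solve~\eqref{FP} when the initial datum is a measure, whether solutions can concentrate in finite or in infinite time, and how they behave at large times. Concentration in infinite time has been obtained for radial solutions with an external potential~\cite{CGV}, and with an additional regular interaction~\cite{CFG}. Our subject is concentration in finite time and what follows it.

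For related models, the following is known. Without diffusion, the attraction collapses mass in finite time for $1\leq\lambda<2$~\cite{CDFLS}. In the planar Keller--Segel model, blow-up creates Dirac masses~\cite{SS}, and solutions can be continued as limits of regularized problems~\cite{Pou,DS,LSV}. In higher dimensions, Fl\"uchter~\cite{Flu} recently constructed a radial continuation in a ball, with a growing atom at the origin. For bosonic Fokker--Planck equations, where the drift is local and the position of the condensate is prescribed, condensates can appear and later disappear~\cite{CHR,Hopf}. For~\eqref{FP}, Calvez, Carrillo and Hoffmann~\cite{CCH} studied the line $q=1-\lambda/N$, on which the two terms scale alike. Their results on equilibria and their simulations indicate that there is no critical mass on this line. We know of no earlier proof that a solution of~\eqref{FP} with $q<1$ and $\lambda>0$ develops an atom in finite time.

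We show that \textbf{Dirac masses do form in finite time}, and we determine their fate. Two exponents govern the answer:
$$\boxed{q_c:=1-\frac\lambda N,\qquad q_*:=\frac{N-2}{N+\lambda-2}.}$$
For $\lambda<2$ we have $1-2/N\leq q_*<q_c<N/(N+\lambda)$, with equality in the first place only for $N=2$. Theorem~\ref{thm:exist} provides global solutions with measure data. Theorems~\ref{thm:exist}, \ref{thm:smooth}, \ref{thm:atom} and~\ref{thm:long} describe them as follows.
\begin{itemize}
\item For $\lambda\geq2$ and $q>N/(N+\lambda)$, absolutely continuous data stay absolutely continuous. For $\lambda<2$ and $q\geq q_c$, every measure is instantly smoothed. In particular, the concentrated minimizers of~\cite{CDFL} are never reached from a density in finite time.
\item For $\lambda<2$ and $q<q_c$, any given amount of mass placed in a sufficiently small ball produces an atom of almost that mass in finite time.
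\item If moreover $q\geq q_*$, which is always true for $N=2$, the atoms evaporate. All solutions are bounded after a time depending only on $N,\lambda,q$.
\item If instead $q<q_*$, the mass of the largest atom never decreases.
\item In both cases every solution resolves, as $t\to\infty$, into at most one Dirac mass and a dispersing part. For $q>1-2/N$ that part converges in total variation to a Barenblatt solution.
\end{itemize}
The exponents have a simple meaning. Near an atom, diffusion and attraction balance when $\rho\sim|x|^{-\lambda/(1-q)}$. This profile is integrable at the origin exactly when $q<q_c$. Its diffusive flux through the sphere of radius $r$ has order $r^{N-2-\lambda q/(1-q)}$, which tends to zero with $r$ exactly when $q<q_*$.

Without symmetry there is no equation for the mass function, and atoms move in a force field that is not Lipschitz. Our main tool is a bounded virial functional centered at a test particle, which is attracted by the solution through a truncated force. One coercivity estimate for this functional (Lemma~\ref{lem:kernel}) gives the formation of atoms, their survival, and their merging at large times. We do not prove uniqueness, and our statements apply to every limit of the regularized problems. Section~\ref{sec:discussion} lists what remains open.

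Section~\ref{sec:cauchy} treats the Cauchy problem and Section~\ref{sec:smooth} the smoothing effect. Atoms are studied in Section~\ref{sec:atom} and large times in Section~\ref{sec:long}. The appendix contains the proof of the coercivity estimate.

\section{The Cauchy problem for measures}\label{sec:cauchy}

Throughout, $N\geq2$, $0<q<1$, $\mu_0$ is a probability measure, and
\begin{equation}\label{H}
\text{either}\quad 0<\lambda<2,\qquad\text{or}\quad\lambda\geq2,\ \ q>\tfrac N{N+\lambda},\ \ \textstyle\int|x|^2\,\rd\mu_0<\infty.
\end{equation}
Constants $c,C>0$ depend only on $N,\lambda,q$ unless we indicate otherwise. We fix a smooth, radial, non-increasing function $\zeta$, equal to $1$ on $B_1$ and supported in $B_2$.

Let $K(z)=|z|^{\lambda-2}z$. For $1\leq\lambda<2$ the kernel $K$ does not decay, while fast diffusion creates heavy tails. We therefore write the force as
$$F[\mu](x)=\int\big(K(x-y)+a(y)\big)\,\rd\mu(y),\qquad a=\begin{cases}(1-\zeta)K&\text{if }1\leq\lambda<2,\\0&\text{otherwise.}\end{cases}$$
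The added term does not depend on $x$, so it is only a choice of frame. A time-dependent translation removes it whenever $\int|y|^{\lambda-1}\rd\mu_t$ is locally integrable in time. As in~\cite{SS,Pou}, we symmetrize the interaction and put
$$H_\phi(x,y)=\tfrac12\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot K(x-y)+\tfrac12\big(\nabla\phi(x)\cdot a(y)+\nabla\phi(y)\cdot a(x)\big).$$
The first term is continuous, with value $0$ on the diagonal.

A \emph{weak solution} is a pair $(\mu,\rho)$, where $(\mu_t)_{t\geq0}$ is a vaguely continuous curve of nonnegative measures of mass at most one, $\rho\geq0$ is a measurable function with $\rho_t\,\rd x\leq\mu_t$ for a.e.\ $t$, and
\begin{equation}\label{weak}
\int\phi\,\rd\mu_t-\int\phi\,\rd\mu_0=\int_0^t\Big(\int\rho_\tau^q\,\Delta\phi\,\rd x-\iint H_\phi\,\rd\mu_\tau\,\rd\mu_\tau\Big)\rd\tau
\end{equation}
for all $\phi\in C_c^\infty(\R^N)$. The measure $\mu_t-\rho_t\,\rd x$ is the mass at infinite density, which does not diffuse. We denote the mass of the largest atom by
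$$M(t):=\max_x\mu_t(\{x\}).$$

A single Dirac mass is always a stationary weak solution, so a selection is needed. For $0<\eps\leq1$ we set
$$P_\eps(u)=(u+\eps)^q-\eps^q,\qquad K^\eps(z)=\zeta(\eps z)\,(|z|^2+\eps^2)^{\frac{\lambda-2}2}z$$
and solve
\begin{equation}\label{reg}
\partial_t\rho^\eps=\Delta P_\eps(\rho^\eps)+\nabla\cdot(\rho^\eps F^\eps).
\end{equation}
Here $a^\eps$ and $F^\eps$ are defined like $a$ and $F[\rho^\eps]$, with $K^\eps$ in place of $K$. The data $\rho^\eps(0)\in C_c^\infty$ are probability densities which converge narrowly to $\mu_0$ and a.e.\ to $(\mu_0)_{\rm ac}$, with bounded second moments if $\lambda\geq2$. Truncation and mollification provide such data. The kernel $K^\eps$ is smooth and compactly supported, and~\eqref{reg} is uniformly parabolic for bounded densities. Classical theory~\cite{LSU} thus gives a global smooth solution of mass one, positive for $t>0$, which decays rapidly in $x$ together with its derivatives.

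We call $(\mu,\rho)$ a \emph{limit solution} if, along a sequence $\eps\to0$, we have $\rho^\eps(t)\rightharpoonup\mu_t$ vaguely for every $t$ and $\rho^\eps\to\rho$ almost everywhere.

\begin{theorem}\label{thm:exist}
Assume~\eqref{H}. Every sequence $\eps\to0$ has a subsequence defining a limit solution, and every limit solution is a weak solution. Moreover:
\begin{enumerate}
\item[(a)] If $\lambda\geq2$, then $\mu_t(\R^N)=1$ for all $t$ and $\rho_t=(\mu_t)_{\rm ac}$ for a.e.\ $t$. If $\mu_0$ is absolutely continuous, so is $\mu_t$ for every $t$.
\item[(b)] If $\lambda<2$, then $\mu_t(\R^N)$ is non-increasing, and it equals $1$ if $q>1-2/N$. If $\rho^\eps(0)\leq k$ for all $\eps$, then $\rho^\eps(t)\leq2k$, and hence $\mu_t\leq2k\,\rd x$, for $t\leq c\,k^{-(2-\lambda)/N}$.
\end{enumerate}
\end{theorem}

\subsection*{Proof of Theorem~\ref{thm:exist}}

\textit{Step 1. The curve $\mu_t$.} Let first $\lambda<2$. Then
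\begin{equation}\label{Kbounds}
|K^\eps(z)|\leq|z|^{\lambda-1},\qquad|DK^\eps(z)|\leq C|z|^{\lambda-2}.
\end{equation}
Hence $K^\eps(x-y)+a^\eps(y)\to0$ as $|y|\to\infty$, uniformly in $\eps$ and locally uniformly in $x$. For $\lambda\geq1$ this kernel is bounded by $C(1+|x|)^{\lambda-1}$. Also, for every measurable set $E$,
\begin{equation}\label{A}
\int_E|\nabla\cdot F^\eps|\,\rd x\leq C\sup_y\int_E|x-y|^{\lambda-2}\,\rd x\leq A\,|E|^{1-\frac2N+\frac\lambda N}
\end{equation}
with $A=A(N,\lambda)$. It follows that $H_\phi$ vanishes at infinity and is the uniform limit of its regularized version. Since $P_\eps(u)\leq u^q\leq1+u$, the functions $t\mapsto\int\phi\rho^\eps$ are uniformly Lipschitz. The Arzel\`a--Ascoli theorem gives $\mu_t$, and the interaction term passes to the limit. Moreover, $F^\eps(t)\to F[\mu_t]$ in $L^1_{\rm loc}$, boundedly in $t$.

Now let $\lambda\geq2$. Put $m_2=\int|x|^2\rho^\eps$ and $I=\iint K^\eps(x-y)\cdot(x-y)\rho^\eps(x)\rho^\eps(y)$, so that $m_2'=2N\int P_\eps(\rho^\eps)-I$. Fix $y$. For $|x-y|\leq1/\eps$ we use Young's inequality
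$$2Nu^q\leq\tfrac12(1+|x-y|^\lambda)u+C(1+|x-y|^\lambda)^{-\frac q{1-q}},$$
whose last term is integrable by~\eqref{H}. For $|x-y|>1/\eps$ we use $P_\eps(u)\leq\eps^{q-1}u\leq|x-y|^2u$. Averaging over $y$ with weight $\rho^\eps$ gives $m_2'+I/2\leq C(1+m_2)$. Thus $m_2$ and $\int I\,\rd t$ are bounded on bounded time intervals. Since
\begin{equation}\label{tails}
|K^\eps(z)|+(\nabla\cdot K^\eps)_+(z)\leq CR^{-1}K^\eps(z)\cdot z\qquad\text{for }|z|\geq R\geq1,
\end{equation}
distant pairs contribute $O(1/R)$ after integration in time. We again obtain equicontinuity and convergence of the interaction term. The limit has mass one and satisfies $\int_0^T\!\int|x|^\lambda\,\rd\mu_t\,\rd t<\infty$.

\smallskip\noindent\textit{Step 2. Convergence almost everywhere.} We use truncations, in the spirit of~\cite{BG}. Fix a smooth concave function $\beta$ with $\beta(u)=u$ on $[0,1]$, $\beta''<0$ on $(1,2)$ and $\beta'=0$ on $[2,\infty)$. Let $\beta_k(u)=k\beta(u/k)$. Then $\beta_k$ is non-decreasing in $k$, and
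$$0\leq\tilde\beta_k(u):=\beta_k(u)-u\beta_k'(u)\leq\min(u,2k)\one_{u>k}.$$
With $S_\eps(u)=\int_0^u\beta_k'P_\eps'$, the chain rule gives
\begin{equation}\label{renorm}
\begin{aligned}
\partial_t\beta_k(\rho^\eps)&=\Delta S_\eps(\rho^\eps)+\nabla\cdot\big(\beta_k(\rho^\eps)F^\eps\big)-\sigma^\eps,\\
\sigma^\eps&:=\beta_k''(\rho^\eps)P_\eps'(\rho^\eps)|\nabla\rho^\eps|^2+\tilde\beta_k(\rho^\eps)\,\nabla\cdot F^\eps.
\end{aligned}
\end{equation}
By Step 1, $\beta_k(\rho^\eps)F^\eps$ and $\tilde\beta_k(\rho^\eps)(\nabla\cdot F^\eps)_+$ are bounded in $L^1_{\rm loc}$ in space-time. Testing with $\zeta(x/R)$ shows that both terms of $\sigma^\eps$ are bounded in $L^1_{\rm loc}$.

Let $\chi(0)=0$ and $\chi'\in C_c^\infty(k,2k)$. Then $|\chi''|+|\chi'|^2\leq C_\chi|\beta_k''|$ and $|\chi|+|\chi-u\chi'|\leq C_\chi\tilde\beta_k$. So $\chi(\rho^\eps)$ is bounded in $L^2_tH^1_{\rm loc}$. By~\eqref{renorm} written for $\chi$, its time derivative is bounded in $L^1_tH^{-N-2}_{\rm loc}$. Hence it is compact in $L^2_{\rm loc}$, by the Aubin--Lions--Simon lemma~\cite{Sim}. Countably many such functions $\chi$ separate the points of $[0,\infty]$, so a subsequence of $\rho^\eps$ converges a.e.\ to some $\rho$. Fatou's lemma gives $\rho_t\,\rd x\leq\mu_t$. As $P_\eps(\rho^\eps(t))$ is bounded in $L^{1/q}$, we get $P_\eps(\rho^\eps)\to\rho^q$ in $L^1_{\rm loc}$, and~\eqref{weak} follows.

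\smallskip\noindent\textit{Step 3. Part (a).} We drop the gradient term in~\eqref{renorm}, bound $\nabla\cdot F^\eps$ by $(\nabla\cdot K^\eps)_+*\rho^\eps$, and pass to the limit using~\eqref{tails}. With $F=F[\mu]$, the measure $h^k=\mu-\beta_k(\rho)$ satisfies
\begin{equation}\label{hk}
\partial_th^k\leq\Delta Q_k+\nabla\cdot(h^kF)+\rho\one_{\rho>k}\nabla\cdot F,\qquad 0\leq Q_k\leq\rho^q\one_{\rho>k},
\end{equation}
with datum $\mu_0-\beta_k((\mu_0)_{\rm ac})$. The field $F$ is monotone, belongs to $L^1_tC^1_{\rm loc}$, and is integrable with respect to $\rd\mu_t\,\rd t$ on bounded time intervals. So the forward flow $\Phi_{\tau,t}$ of $-F$ is global, $C^1$ in $x$, and $1$-Lipschitz.

Letting $k\to\infty$, we find that $\nu=\mu-\rho$ satisfies $\partial_t\nu\leq\nabla\cdot(\nu F)$, and its datum $\nu_0$ is the singular part of $\mu_0$. We test with $\zeta(x/R)\phi(\Phi_{\tau,t}(x))$, where $\phi\geq0$, and let $R\to\infty$. This gives $\nu_t\leq(\Phi_{0,t})_\#\nu_0$ for a.e.\ $t$. Lipschitz maps preserve null sets, so $\nu_t$ is singular. If $\nu_0=0$, then $\nu=0$, and~\eqref{hk} shows that $\operatorname{ess\,sup}_{t\leq T}\int\phi\,\rd h^k_t\to0$ as $k\to\infty$. The densities $\rho_t$ are then locally uniformly integrable. By vague continuity, every $\mu_t$ is absolutely continuous.

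\smallskip\noindent\textit{Step 4. Part (b).} If $(1+|x|)|\nabla\phi|+|D^2\phi|\leq1$, then
\begin{equation}\label{HR}
|H_{\phi(\cdot/R)}|\leq CR^{\lambda-2}\qquad\text{for }R\geq1.
\end{equation}
This follows by scaling for $\lambda<1$, and from the bound in Step 1 for $\lambda\geq1$. By~\eqref{HR} and H\"older's inequality,
\begin{equation}\label{tight}
\Big|\int\zeta(x/R)\,\rd(\mu_t-\mu_0)\Big|\leq Ct\big(R^{N(1-q)-2}+R^{\lambda-2}\big).
\end{equation}
This gives conservation of mass for $q>1-2/N$. A cutoff argument based on the same two bounds extends~\eqref{weak} to all smooth $\phi$ with $|D^j\phi|\leq C(1+|x|)^{2-N-j}$ for $j\leq2$. For $N\geq3$ we take the superharmonic function $\phi=(1+|x|^2/R^2)^{1-N/2}$ and let $R\to\infty$, which shows that the mass is non-increasing. Finally, $\nabla\cdot F^\eps\leq C\|\rho^\eps\|_\infty^{(2-\lambda)/N}$, and the last claim follows from the maximum principle.\qed

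\section{Smoothing and evaporation}\label{sec:smooth}

From now on $0<\lambda<2$. We write
$$\theta:=q_c-q=1-q-\frac\lambda N,\qquad b:=\frac1{2-N(1-q)}\quad\text{when }q>1-\frac2N.$$

\begin{theorem}\label{thm:smooth}
Let $0<\lambda<2$ and $q\geq q_*$. There are constants $C$ and $T_*$, depending only on $N,\lambda,q$, such that every limit solution satisfies $\mu_t\leq Ct^{-Nb}\,\rd x$
\begin{enumerate}
\item[(a)] for all $t\geq T_*$, if $q<q_c$;
\item[(b)] for all $t>0$, if $q=q_c$;
\item[(c)] for all $0<t\leq T_*$, if $q>q_c$. In this case $\mu_t\leq CT_*^{-Nb}\,\rd x$ for $t\geq T_*$.
\end{enumerate}
Moreover, $\mu_t=\rho_t\,\rd x$ for almost all of these times.
\end{theorem}

In case (a) the equation is supercritical, and we shall see that atoms do form. The theorem says that none of them lives beyond the time $T_*$.

\subsection*{Proof of Theorem~\ref{thm:smooth}}
We work with $\rho^\eps$ and estimate the mass above the level $k$,
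$$D(t,k)=\int(\rho^\eps(t,x)-k)_+\,\rd x.$$
As in symmetrization arguments~\cite{Tal,KY}, the isoperimetric inequality makes $D$ a subsolution of a one-dimensional problem. We compare it with a power of $k$ plus a constant, which plays the role of an atom. The condition $q\geq q_*$ allows us to lower this constant at a fixed rate.

Choose $p>1$ such that
\begin{equation}\label{p}
N(1-q)\leq\lambda p,\qquad(N-2)p\leq Nq.
\end{equation}
If $q<q_c$ we take $p=N(1-q)/\lambda$, and then the second inequality is exactly $q\geq q_*$. If $q\geq q_c$, every $p$ close enough to $1$ works.

\begin{lemma}\label{lem:barrier}
There is $\delta_0>0$, independent of $p$, with the following property. Let $\eps\leq k_1$ and $0<v\leq k_1$. Assume that $D(t,k_1)\leq m$ for $t\geq t_1$, and that
\begin{equation}\label{small}
p\,k_1^{2-q}v^{-1}\big((p-1)m/v\big)^{\lambda/N}\leq\delta_0.
\end{equation}
Then $D(t,k)\leq m\big(1+\frac{k-k_1}v\big)^{1-p}$ for all $k\geq k_1$ and $t\geq t_1+C_p\,k_1^{1-q}(m/v)^{2/N}$.
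\end{lemma}

\begin{proof}
Put $y=1+(k-k_1)/v$ and $\bar D(k)=my^{1-p}$. Then
$$s:=-\bar D'=(p-1)\frac mv\,y^{-p},\qquad\bar D''=\frac{ps}{vy},\qquad k\leq k_1y.$$
For a rate $j>0$ chosen below, we claim that
$$D(t,k)-\bar D(k)-m+j(t-t_1)\leq0\qquad\text{on }[t_1,t_1+m/j]\times[k_1,\infty).$$
This holds for $t=t_1$, for $k=k_1$, and for large $k$. If it fails, the left side has a positive maximum at some $(t,k)$ with $t>t_1$ and $k>k_1$. There the convex function $D(t,\cdot)$ is touched from above by a smooth function. Hence $|\{\rho^\eps=k\}|=0$ and $|\{\rho^\eps>k\}|=s$, and the layers $E_\delta=\{k<\rho^\eps\leq k+\delta\}$ satisfy $\liminf_{\delta\to0}|E_\delta|/\delta\leq\bar D''$. Moreover,
$$-j\leq\partial_tD=-\lim_{\delta\to0}\frac1\delta\int_{E_\delta}P_\eps'(\rho^\eps)|\nabla\rho^\eps|^2+k\int_{\{\rho^\eps>k\}}\nabla\cdot F^\eps.$$
The $L^1$ Sobolev inequality for $\min((\rho^\eps-k)_+,\delta)$ and the Cauchy--Schwarz inequality give
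$$c\,\delta^2\,|\{\rho^\eps>k+\delta\}|^{2-2/N}\leq|E_\delta|\int_{E_\delta}|\nabla\rho^\eps|^2.$$
Using also $P_\eps'(k)\geq q(2k)^{q-1}$ and~\eqref{A}, we obtain
$$-j\leq-c\,k^{q-1}\frac{s^{2-2/N}}{\bar D''}+Aks^{1-\frac2N+\frac\lambda N}\leq-s^{1-\frac2N}\Big(\frac cp\,k_1^{q-1}v\,y^q-Ak_1y\,s^{\frac\lambda N}\Big).$$
By~\eqref{small} and the first inequality in~\eqref{p}, the second term in the bracket is at most half of the first, provided $\delta_0\leq c/(2A)$. By the second inequality in~\eqref{p}, $y^qs^{1-2/N}$ is smallest at $y=1$. We therefore reach a contradiction if
$$j=\frac c{4p}\,k_1^{q-1}v\,\big((p-1)m/v\big)^{1-2/N}.$$
So $D\leq\bar D$ at time $t_1+m/j$. The argument also applies with any later time in place of $t_1$.
\end{proof}

We now iterate the lemma to prove that, for some $\delta_1>0$ depending on $p$,
\begin{equation}\label{DG}
\left.\begin{gathered}\eps\leq k,\quad k^\theta m^{\lambda/N}\leq\delta_1,\\ D(t,k)\leq m\leq1\ \text{ for }t\geq t_1\end{gathered}\right\}\ \Longrightarrow\ \rho^\eps(t)\leq2k\ \text{ for }t\geq t_1+C_p\,k^{-\frac1{Nb}}.
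\end{equation}
Choose $Y\geq1$ with $\kappa:=(1+Y)^{1-p}\leq2^{-1-N/\lambda}$. At step $i\geq0$ we use the level $(2-2^{-i})k$, the width $v=2^{-i-1}k/Y$ and the bound $\kappa^im$. The left side of~\eqref{small} is at most $C_pk^\theta m^{\lambda/N}$, uniformly in $i$. So the lemma applies and gives the bound $\kappa^{i+1}m$ at the next level. The waiting times are at most $C_pk^{1-q-2/N}(2\kappa)^{2i/N}$, which is summable in $i$. This proves~\eqref{DG}.

Take $m=1$ and $t_1=0$. The condition $k^\theta\leq\delta_1$ holds for all small $k$ if $q<q_c$, and for all large $k$ if $q>q_c$. This gives the bounds (a) and (c) for $\rho^\eps(t)$, once $\eps$ is small.

If $q=q_c$, we choose $p$ with $p(p-1)^{\lambda/N}\leq\delta_0$. Lemma~\ref{lem:barrier} with $k_1=v=k$ and $m=1$ gives $D(t,\Lambda k)\leq\Lambda^{1-p}$ for all $\Lambda\geq1$ and $t\geq Ck^{-1/(Nb)}$. For a fixed large $\Lambda$ we can apply~\eqref{DG} at the level $\Lambda k$, which gives (b). The theorem follows by letting $\eps\to0$.\qed

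\begin{remark}[No critical mass]
The force entered the proof only through~\eqref{A}, and the size of $A$ was irrelevant. So (b) holds for every strength of the interaction, or equivalently for every mass. This confirms for the evolution, in all dimensions $N\geq2$ and for all $0<\lambda<2$, the absence of criticality indicated in~\cite{CCH}.
\end{remark}

\section{Formation and survival of Dirac masses}\label{sec:atom}

The results of this section hold for all weak solutions, so they do not depend on the regularization.

\begin{theorem}\label{thm:atom}
Let $0<\lambda<2$ and $q<q_c$, and let $(\mu,\rho)$ be a weak solution.
\begin{enumerate}
\item[(a)] For every $\eta>0$ there are $r_\eta,C_\eta>0$, depending only on $\eta,N,\lambda,q$, with the following property. For every ball $B_\varrho(x_0)$ with $\varrho\leq r_\eta$ there is a time $0<t_1\leq C_\eta\varrho^{2-\lambda}$ such that
$$M(t)\geq\mu_0(B_\varrho(x_0))-\eta\qquad\text{for all }t\in[t_1,2t_1].$$
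\item[(b)] If $q<q_*$, then $M$ is non-decreasing.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:smooth} shows that both ranges are sharp: (a) fails for $q\geq q_c$, and (b) fails for $q\geq q_*$.

\subsection*{Proof of Theorem~\ref{thm:atom}}
We follow a cluster of mass with a window whose center $\xi(t)$ is attracted by the cluster. If the cluster dominates its neighborhood, the attraction pushes mass into the window. We can then shrink the radius $r(t)$ of the window to zero in finite time, losing little mass.

For use in Section~\ref{sec:long}, we allow some perturbations of~\eqref{weak}. Let $h_t$ be a vaguely right-continuous curve with $0\leq h_t\leq\mu_t$ such that, for $t_0\leq t'<t$,
\begin{multline}\label{P}
\int\phi\,\rd(h_t-h_{t'})=\int_{t'}^t\Big(\int Q\,\Delta\phi\,\rd x-\iint H_\phi\,\rd h_\tau\,\rd h_\tau-\int f\cdot\nabla\phi\,\rd h_\tau\Big)\rd\tau\\
+\int_{(t',t]\times\R^N}\phi\,\rd\sigma.
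\end{multline}
Here $0\leq Q\leq\rho^q$ and $\sigma$ is a finite signed measure. The field $f$ is bounded by a multiple of $(1+|x|)^{(\lambda-1)_+}$, and its Lipschitz constant $\omega(t)$ in $x$ is bounded. A weak solution corresponds to $h=\mu$, $Q=\rho^q$, $f=0$ and $\sigma=0$.

Let $K_r(z)=\max(r,|z|)^{\lambda-2}z$. Given a positive $C^1$ function $r(t)$, we define the center by
\begin{equation}\label{center}
\xi'(t)=\int\big(K_{r(t)}(y-\xi(t))-a(y)\big)\,\rd h_t(y)-f(t,\xi(t)).
\end{equation}
The right side is Lipschitz in $\xi$ and bounded by a multiple of $r^{\lambda-1}+1+|\xi|$. So $\xi$ exists as long as $r$ does. We introduce
$$G=(1+|x|^2)^{-N},\quad w=(1+|x|^2)^{-N-1},\quad X=xw,\quad g=w\min(|x|^2,|x|^\lambda),\quad e=1-\tfrac\lambda2.$$
Then $\nabla G=-2NX$ and $|\Delta G|\leq Cw$. Let $\hat h_t$ be the image of $h_t$ under $x\mapsto(x-\xi(t))/r(t)$, and put
$$J(t)=\int G\,\rd\hat h_t,\qquad\mathcal D(t)=\frac1{r^2}\int Q\;w\Big(\frac{x-\xi}r\Big)\rd x.$$
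We insert $G((x-\xi(t))/r(t))$ in~\eqref{P}, which is allowed by the cutoff argument following~\eqref{tight}. The terms containing $a$ cancel, and $f$ appears only through $f(t,x)-f(t,\xi)$. As measures in $t$, we obtain
\begin{equation}\label{dJ}
\rd J\geq\Big(Nr^{\lambda-2}\iint\Gamma\,\rd\hat h\,\rd\hat h+2N\frac{r'}r\int|x|^2w\,\rd\hat h-C\mathcal D-C\omega\Big)\rd t-|\sigma|(\rd t\times\R^N),
\end{equation}
where
$$\Gamma(x,y)=\big(X(x)-X(y)\big)\cdot K(x-y)+X(x)\cdot K_1(y)+X(y)\cdot K_1(x).$$
The last two terms of $\Gamma$ come from the motion of the center. The following estimate is proved in the appendix.

\begin{lemma}\label{lem:kernel}
The function $\Gamma$ is bounded. There are $c_1,\eta_1\in(0,\frac12)$ with the following property. Let $\hat h\geq0$ have mass at most one, and let $m>0$ and $\Lambda\in[2,\infty]$ satisfy
$$\hat h(B_\Lambda)\leq m,\qquad\Lambda^{-e}\leq\eta_1m,\qquad\int G\,\rd\hat h\geq(1-\eta_1)m.$$
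Then
$$\iint\Gamma\,\rd\hat h\,\rd\hat h\geq c_1m\int g\,\rd\hat h+c_1m\inf_{|y|\leq1}\int w(x)|x-y|^\lambda\,\rd\hat h(x)-C\Lambda^{-3e}.$$
\end{lemma}

The first term on the right will pay for shrinking the window. To see this, note that for every $\Theta\geq1$,
\begin{equation}\label{W}
|x|^2w(x)\leq\Theta\,g(x)+\Theta^{-1}|x|^{-e}\one_{|x|>1}.
\end{equation}
Indeed, the first term suffices when $|x|^{2e}\leq\Theta$, and otherwise we use $|x|^2w\leq|x|^{-3e}$.

Fix $0<\gamma<\min(\lambda,2-\lambda,N\theta)$, so that $\gamma<1$. Given a length $L$, a mass $m$ and a final time $T$, we define $r(t)$ for $t<T$ by
\begin{equation}\label{radius}
T-t=\frac2{c_1m}\int_0^{r(t)}\Theta(u)\,u^{1-\lambda}\,\rd u,\qquad\Theta(u)=\max\Big(\frac uL,\frac Lu\Big)^\gamma.
\end{equation}

\begin{lemma}\label{lem:collapse}
There is $\eta_2>0$ with the following property. Let $h$, $\xi$ and $r$ satisfy~\eqref{P}, \eqref{center} and~\eqref{radius} on $[t_0,T)$. Let $r_0=r(t_0)$ and $R\in[2r_0,\infty]$, and assume that $h_t(B_R(\xi(t)))\leq m$ on $[t_0,T)$. If
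$$\mathcal E:=m-J(t_0)+2\Big(\frac{r_0}R\Big)^e+\int_{t_0}^T\big(R^{\lambda-2}+\mathcal D+\omega\big)\rd t+|\sigma|\big((t_0,T)\times\R^N\big)\leq\eta_2m,$$
then $M(T)\geq m-C\mathcal E$.
\end{lemma}

\begin{proof}
Put $\Lambda=R/r$ and $\vartheta=m-J+2(r_0/R)^e$. We have
$$0\leq\int_{B_\Lambda}(1-G)\,\rd\hat h\leq m-J+\Lambda^{-e}.$$
Hence $\vartheta\geq\Lambda^{-e}$ and $\int_{|x|>1}|x|^{-e}\,\rd\hat h\leq2\vartheta$. As long as $\vartheta\leq\eta_1m$, Lemma~\ref{lem:kernel} applies. By~\eqref{radius}, $r'/r=-c_1mr^{\lambda-2}/(2\Theta(r))$. So when we insert~\eqref{W} in~\eqref{dJ}, the terms containing $g$ cancel, and
$$\rd\vartheta\leq4N\frac{|r'|}{r\,\Theta(r)}\,\vartheta\,\rd t+C\big(R^{\lambda-2}+\mathcal D+\omega\big)\rd t+|\sigma|(\rd t\times\R^N).$$
Since $\int_0^\infty\rd u/(u\Theta(u))=2/\gamma$, Gronwall's lemma gives $\vartheta\leq C\mathcal E$ up to and including the first time at which $\vartheta$ reaches $\eta_1m$. If $C\eta_2<\eta_1$, there is no such time. Thus $J\geq m-C\mathcal E$ on $[t_0,T)$.

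As $\gamma<1$, the function $r^{\lambda-1}$ is integrable on $(t_0,T)$. So $\xi(t)$ has a limit $\xi(T)$. Since $r(t)\to0$ and $h_t\leq\mu_t$, vague continuity gives $\mu_T(\bar B_\delta(\xi(T)))\geq\limsup_{t\to T}J(t)$ for every $\delta>0$. We let $\delta\to0$.
\end{proof}

\noindent\textit{Part (a).} We may assume that $\mu_0(B_\varrho(x_0))\geq\eta$. We shall choose $\delta$ small, then $\Lambda_0$ large, and then $r_\eta$ small, all depending on $\eta$. Among the radii $\Lambda_0^{3i}\varrho$ with $0\leq i\leq1/\delta$ there is one, say $r_1$, for which
$$\mu_0\big(B_{\Lambda_0^3r_1}(x_0)\setminus B_{r_1}(x_0)\big)\leq\delta.$$
We apply Lemma~\ref{lem:collapse} to $h=\mu$, with $t_0=0$, $\xi(0)=x_0$ and
$$m=\mu_0(B_{r_1}(x_0))+2\delta,\qquad R=\Lambda_0^2r_1\leq1,\qquad L=r_0\in\big[\Lambda_0r_1,\,2^{\frac1{2-\lambda}}\Lambda_0r_1\big].$$
By~\eqref{radius}, $T$ is a constant multiple of $r_0^{2-\lambda}/m$. As $r_0$ varies, $T$ ranges over an interval $[t_1,2t_1]$ with $t_1\leq C_\eta\varrho^{2-\lambda}$.

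To bound the mass in $B_R(\xi(t))$, we repeat the computation leading to~\eqref{dJ} with the test function $\zeta((x-\xi)/R)$. The kernel $\Gamma$ remains bounded when $X$ is replaced by $\nabla\zeta$, and $|K_r-K_R|\leq r^{\lambda-1}+R^{\lambda-1}$. Therefore
$$\frac{\rd}{\rd t}\int\zeta\Big(\frac{x-\xi}R\Big)\rd\mu_t\leq C\big(R^{\lambda-2+N\theta}+R^{\lambda-2}+R^{-1}r^{\lambda-1}\big).$$
The integral of the right side over $(0,T)$ is at most $C\eta^{-1}(\Lambda_0^{\lambda-2}+\Lambda_0^{-1})\leq\delta$, and the initial value is at most $m-\delta$. Hence $\mu_t(B_R(\xi(t)))\leq m$.

H\"older's inequality gives $\mathcal D\leq Cr^{\lambda-2+N\theta}$. Since $\gamma<N\theta$, it follows that $\int_0^T\mathcal D\,\rd t\leq Cr_0^{N\theta}/m$. Also $J(0)\geq(m-2\delta)(1+\Lambda_0^{-2})^{-N}$. Altogether,
$$\mathcal E\leq2\delta+C\Lambda_0^{-e}+C\eta^{-1}\big(\Lambda_0^{\lambda-2}+r_0^{N\theta}\big)\leq3\delta.$$
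For small $\delta$ the lemma gives $M(T)\geq m-C\delta\geq\mu_0(B_\varrho(x_0))-\eta$.

\smallskip\noindent\textit{Part (b).} We now take $h=\mu$ and keep $r$ constant. We shall use that, since $\mu_t$ is a finite measure,
\begin{equation}\label{Mlim}
M(t)=\lim_{r\to0}\,\sup_\xi\int G\Big(\frac{x-\xi}r\Big)\rd\mu_t.
\end{equation}
Let $\mu_{t_0}(\{x_0\})=M(t_0)=:M_0>0$ and $m=(1+\eta_1/2)M_0$. For some $R>0$, the inequalities
$$\mu_t(\bar B_{2R}(x_0))<m,\qquad\mu_t(\{R/2\leq|x-x_0|\leq2R\})<M_0/2$$
hold at $t=t_0$. By vague continuity they hold on an interval $[t_0,t_0+\tau]$. We take $r$ small and $\xi(t_0)=x_0$, so that $J(t_0)\geq M_0>(1-\eta_1/2)m$.

As long as $|\xi-x_0|\leq R$ and $J\geq(1-\eta_1)m$, Lemma~\ref{lem:kernel} applies with $\Lambda=R/r$. Put $\hat\rho(x)=r^N\rho_t(\xi+rx)$. We keep the second term of the lemma and use Young's inequality:
\begin{align*}
J'&\geq r^{\lambda-2}\inf_{|y|\leq1}\int w\,\big(c_1m|x-y|^\lambda\hat\rho-Cr^{N\theta}\hat\rho^{\,q}\big)\rd x-CR^{\lambda-2}(r/R)^e\\
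&\geq-C_m\,r^{N-2-\frac{\lambda q}{1-q}}\sup_{|y|\leq1}\int w\,|x-y|^{-\frac{\lambda q}{1-q}}\,\rd x-CR^{\lambda-2}(r/R)^e.
\end{align*}
The condition $q<q_*$ means that $\lambda q/(1-q)<N-2$. So the last integral is bounded, and $J\geq M_0-o(1)$ as $r\to0$. On the other hand, $|\xi-x_0|=R$ would force $J\leq M_0/2+o(1)$. For small $r$, both conditions therefore hold on the whole interval. By~\eqref{Mlim}, $M\geq M(t_0)$ on $[t_0,t_0+\tau]$.

It remains to exclude a downward jump from the left. For fixed $r$ we have $J'\geq-C_r$, because $\Gamma$ is bounded. If we start the center at a largest atom at time $t'<t$, we find that the supremum in~\eqref{Mlim} is at least $M(t')-C_r(t-t')$. Hence $M(t)\geq\limsup_{t'\uparrow t}M(t')$. The two properties together show that $M$ is non-decreasing.\qed

\section{Behavior at large times}\label{sec:long}

For $q>1-2/N$, the Barenblatt solutions of $\partial_tU=\Delta U^q$ are
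$$U_L(t,x)=t^{-Nb}\big(L+c_0t^{-2b}|x|^2\big)^{-\frac1{1-q}},\qquad c_0=\frac{b(1-q)}{2q},\quad L\in(0,\infty].$$
There is exactly one for each finite mass, with $U_\infty=0$. They describe the large time behavior of the pure fast diffusion equation, whose solutions lose mass at infinity when $q<1-2/N$; see~\cite{Vaz}. We write $\|\cdot\|$ for the total variation norm.

\begin{theorem}\label{thm:long}
Let $0<\lambda<2$ and $q<q_c$, and let $(\mu,\rho)$ be a limit solution starting from any probability measure. Then $M_\infty=\lim_{t\to\infty}M(t)$ exists. Let $x(t)$ be the position of a largest atom, and put $\mu_t^\circ=\mu_t-M(t)\delta_{x(t)}$.
\begin{enumerate}
\item[(a)] For every $k>0$ we have $\|(\mu_t^\circ-k\,\rd x)_+\|\to0$ as $t\to\infty$.
\item[(b)] If $q<1-2/N$, then $\|\mu_t-M_\infty\delta_{x(t)}\|\to0$.
\item[(c)] If $q>1-2/N$ and $U$ is the Barenblatt solution of mass $1-M_\infty$, then
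$$\big\|\mu_t-M_\infty\delta_{x(t)}-U(t)\,\rd x\big\|\to0.$$
\item[(d)] If $q\geq q_*$, then $M_\infty=0$. If $\mu_0$ is not purely singular, then $M_\infty<1$.
\end{enumerate}
\end{theorem}

For example, let $\rho^\eps(0)=\mu_0$ be a smooth density supported in a ball of radius $r_\eta$, with $\eta<1$. The solution is bounded for a while, and then acquires an atom of mass at least $1-\eta$. If $q\geq q_*$, the atom disappears completely. If $q<q_*$, then $1-\eta\leq M_\infty<1$, so the concentration is permanent and partial.

\subsection*{Proof of Theorem~\ref{thm:long}}
At low densities diffusion dominates. We use this to show that the dense part of the solution satisfies~\eqref{P} with perturbations that are integrable over all times. Lemma~\ref{lem:collapse}, started with a very large window, then gathers the whole dense part into one atom. We write $s(t,k)=|\{\rho_t>k\}|$.

\begin{lemma}\label{lem:levels}
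Let $N\geq3$ and $q<q_c$. There is $k_0>0$ such that the following holds.
\begin{enumerate}
\item[(a)] For $0<k\leq2k_0$ we have $\int_0^\infty k^qs(t,k)^{1-2/N}\,\rd t\leq C$.
\item[(b)] For all $T>0$ we have $1-M(T)\geq c\int\min((\mu_0)_{\rm ac},k_0)\,\rd x$.
\item[(c)] For $0<k\leq k_0$, the measure $h=\mu-\beta_k(\rho)$ has a right-continuous version which satisfies~\eqref{P} for all positive times, with $0\leq Q\leq\rho^q\one_{\rho>k}$, $\omega\in L^1(0,\infty)$ and $|\sigma|((0,\infty)\times\R^N)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Parts (a) and (b).} Fix $T$. Let $s^\eps(t,k)=|\{\rho^\eps(t)>k\}|\leq1/k$, and put
$$Y(k)=\int_0^Tk^qs^\eps(t,k)^{1-\frac2N}\,\rd t,\qquad\mathcal B_k(t)=\int\beta_k(\rho^\eps(t))\,\rd x\leq1.$$
We integrate~\eqref{renorm} over $(0,T)\times\R^N$. By~\eqref{A}, the $L^1$ norm of the second term of $\sigma^\eps$ is at most $2Ak^\theta Y(k)$. For $k\geq\eps$, the absolute value of the first term is at least $ck^q|\nabla\psi(\rho^\eps/k)|^2$, where $\psi(u)=\int_0^u|\beta''|^{1/2}$. Sobolev's inequality now gives
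\begin{equation}\label{Y}
\mathcal B_k(0)+cY(2k)\leq\mathcal B_k(T)+2Ak^\theta Y(k).
\end{equation}
Choose $k_0\leq1/2$ with $2Ak_0^\theta\leq c/4$, and put $\mathcal B=\mathcal B_{k_0}(T)$. Then $Y(2k)\leq\mathcal B/c+Y(k)/4$ for $\eps\leq k\leq k_0$. We iterate this $i$ times and use the trivial bound $Y(u)\leq T/u$ for $u\leq1$. This gives $Y(k)\leq C\mathcal B+2^{-i}T/k$ whenever $k\leq2k_0$ and $2^{-i}k\geq\eps$. Thus
\begin{equation}\label{Y2}
Y(k)\leq C\mathcal B+o(1)\qquad\text{as }\eps\to0,
\end{equation}
and (a) follows from Fatou's lemma.

By~\eqref{Y} and~\eqref{Y2}, $\mathcal B_{k_0}(0)\leq C\mathcal B+o(1)$. For every ball $E$ we have $\mathcal B\leq1-\int_E\rho^\eps(T)+2k_0|E|$. Hence $\limsup_{\eps\to0}\mathcal B\leq1-M(T)$, and Fatou's lemma gives (b).

\smallskip\noindent\textit{Part (c).} The same integration of~\eqref{renorm} shows that the $L^1$ norm of $\sigma^\eps$ on $(0,T)\times\R^N$ is at most $1+4Ak^\theta Y(k)$. By~\eqref{Y2}, this is at most $C+o(1)$, with $C$ independent of $T$. So a subsequence of $\sigma^\eps$ converges vaguely to a finite measure $\sigma$ on $(0,\infty)\times\R^N$. We pass to the limit in~\eqref{renorm} and subtract the result from~\eqref{weak}. Expanding the quadratic term with $\mu=h+\ell$, where $\ell=\beta_k(\rho)$, we obtain~\eqref{P} in the sense of distributions, with
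$$f=F[\ell],\qquad Q=\int_0^\rho\big(1-\beta_k'(u)\big)\,qu^{q-1}\,\rd u.$$
The functions $t\mapsto\int\phi\,\rd h_t$ have locally bounded variation, which provides the right-continuous version. Since $\ell\leq2k$ and $\int\ell\leq1$, the field $f$ has the required bounds. Finally, $\ell\leq\min(\rho,2k)$, so the layer cake formula and (a) give
$$\int_0^\infty\omega\,\rd t\leq C\int_0^{2k}\!\!\int_0^\infty s(t,u)^{1-\frac2N+\frac\lambda N}\,\rd t\,\rd u\leq C\int_0^{2k}u^{\theta-1}\,\rd u<\infty.\qedhere$$
\end{proof}

If $q\geq q_*$, Theorem~\ref{thm:smooth} gives $M_\infty=0$ and part (a), and part (b) is void. In Steps 1 and 2 we assume that $q<q_*$, which forces $N\geq3$. The limit $M_\infty$ then exists by Theorem~\ref{thm:atom}(b), and part (d) follows from Lemma~\ref{lem:levels}(b).

\smallskip\noindent\textit{Step 1. The dense part becomes one atom.} Fix $k\leq k_0$ and let $h$ be as in Lemma~\ref{lem:levels}(c). We test~\eqref{P} with $\zeta(x/R)$ and let $R\to\infty$, using~\eqref{HR} and $Q\leq k^{q-1}\rho$. This gives $\|h_t\|-\|h_{t'}\|=\sigma((t',t]\times\R^N)$. So $\|h_t\|$ has a limit $m_\infty$. As $\mu_t-h_t\leq2k\,\rd x$, the atoms of $\mu_t$ are those of $h_t$, and $M_\infty\leq m_\infty$. We claim that equality holds, and we may assume that $m_\infty>0$.

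Let $\delta>0$ be small, and choose $t_0$ with $|\sigma|((t_0,\infty)\times\R^N)+\int_{t_0}^\infty\omega\leq\delta$. We apply Lemma~\ref{lem:collapse} with
$$m=\|h_{t_0}\|+\delta\geq m_\infty,\qquad R=\infty,\qquad L=1,\qquad\xi(t_0)=0,$$
and with an arbitrary large final time $T$. By~\eqref{radius}, $r(t)=\bar r(T-t)$ for a function $\bar r$ which does not depend on $T$. As $T\to\infty$ we have $r(t_0)\to\infty$, so $m-J(t_0)\to\delta$. H\"older's inequality gives
$$\mathcal D(T-\tau)\leq C\,\bar r(\tau)^{-2}\min\big(\bar r(\tau)^N,\,s(T-\tau,k)\big)^{1-q}.$$
If we replace $s$ by its upper bound $1/k$, the right side is integrable over $\tau\in(0,\infty)$. Indeed,
$$\int_0^\infty\Theta(u)\,u^{-1-\lambda}\min(u^N,1/k)^{1-q}\,\rd u<\infty$$
because $\gamma<\min(\lambda,N\theta)$. By Lemma~\ref{lem:levels}(a), $s(T-\cdot,k)\to0$ in measure on bounded intervals. Dominated convergence yields $\int_{t_0}^T\mathcal D\,\rd t\to0$.

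Thus $\mathcal E\leq3\delta$ for all large $T$, and $M(T)\geq m_\infty-C\delta$. This proves the claim. With $\ell_t=\mu_t-h_t\leq2k\,\rd x$, we conclude that
\begin{equation}\label{split}
\|\mu_t^\circ-\ell_t\|=\|h_t\|-M(t)\to0.
\end{equation}
Since $k$ can be taken arbitrarily small, part (a) follows. From now on $k=k_0$.

\smallskip\noindent\textit{Step 2. Bounds on the dilute part.} Lemma~\ref{lem:levels}(a) and $s(t,u)\leq1/u$ give
$$\int_0^\infty s(t,u)\,\rd t\leq Cu^{-q-2/N}\qquad\text{for }u\leq2k_0.$$
If $q<1-2/N$, we integrate over $u$ and obtain $\int_0^\infty\|\ell_t\|\,\rd t<\infty$. By~\eqref{split}, $\liminf_{t\to\infty}\|\mu_t\|=M_\infty$. The mass is non-increasing, so it converges to $M_\infty$, which proves part (b).

If $q>1-2/N$, we fix $1<p<q+2/N$. Then
$$\int_T^{2T}\!\!\int\ell_t^p\,\rd x\,\rd t\leq C\int_0^\infty u^{p-1}\min\big(T/u,\,u^{-q-2/N}\big)\,\rd u\leq CT^{1-Nb(p-1)}.$$
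In terms of $\tilde\ell_t(y)=t^{Nb}\ell_t(t^by)$, this reads
\begin{equation}\label{Lp}
\int_T^{2T}\|\tilde\ell_t\|_{L^p}^p\,\frac{\rd t}t\leq C.
\end{equation}
For $q\geq q_*$ we set $\ell_t=\mu_t$ for $t\geq T_*$. Then~\eqref{split} and~\eqref{Lp} hold for large times by Theorem~\ref{thm:smooth}. The remaining steps therefore cover all of $1-2/N<q<q_c$.

\smallskip\noindent\textit{Step 3. Comparison with the Barenblatt solutions.} Let $0<L<\infty$ and $t\geq1$. We write
\begin{multline*}
\partial_t(U_L-\rho^\eps)=\Delta\big(P_\eps(U_L)-P_\eps(\rho^\eps)\big)+\nabla\cdot\big((U_L-\rho^\eps)F^\eps\big)\\
+\Delta\big(U_L^q-P_\eps(U_L)\big)-\nabla\cdot(U_LF^\eps).
\end{multline*}
The third term is dominated by $C(U_L^{q-1}|\Delta U_L|+U_L^{q-2}|\nabla U_L|^2)\leq C_LU_L$, so it tends to zero in $L^1$ as $\eps\to0$. By the kernel bounds in Step 1 of the proof of Theorem~\ref{thm:exist} and by scaling, the $L^1$ norm of the fourth term is at most $C_Lt^{-b(2-\lambda)}$. This is integrable on $(1,\infty)$, because $q<q_c$ means $b(2-\lambda)>1$.

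The set $\{U_L>\rho^\eps\}$ has compact complement. In the variable $y=t^{-b}x$ it is the set $\{Z^\eps>L\}$, where
$$Z^\eps(t,y)=\big(t^{Nb}\rho^\eps(t,t^by)\big)^{q-1}-c_0|y|^2.$$
By Sard's theorem its boundary is smooth for a.e.\ $L$. Integrating over this set, we find that for a.e.\ $(t,L)$,
\begin{equation}\label{kato}
\frac\rd{\rd t}\int(U_L-\rho^\eps)_++\int_{\{\rho^\eps=U_L\}}P_\eps'(U_L)\,|\nabla(U_L-\rho^\eps)|\,\rd\mathcal H^{N-1}\leq C_Lt^{-b(2-\lambda)}+o(1).
\end{equation}
Here $C_L$ is locally bounded in $L$, and $o(1)\to0$ as $\eps\to0$, locally uniformly in $(t,L)$.

We draw two consequences. First, we drop the surface term and let $\eps\to0$. For a.e.\ $t'\geq1$, for all $t>t'$ and, by continuity, for all $L$,
\begin{equation}\label{mono}
\big\|(U_L(t)\,\rd x-\mu_t)_+\big\|\leq\int\big(U_L(t')-\rho_{t'}\big)_+\,\rd x+C_L\,(t')^{1-b(2-\lambda)}.
\end{equation}
Second, we integrate~\eqref{kato} over $t$ and over $L\in(1/R,R)$. On the surface we have $|\nabla(U_L-\rho^\eps)|=|\partial_LU_L|\,t^{-b}|\nabla_yZ^\eps|$. For $|y|\leq R$ and small $\eps$ we also have $P_\eps'(U_L)|\partial_LU_L|\geq c_Rt^{-Nbq}$. We apply the coarea formula, use $Nb(1-q)-2b=-1$, and let $\eps\to0$. This gives
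\begin{equation}\label{fisher}
\int_1^\infty\int_{B_R}|\nabla_yZ_R|^2\,\rd y\,\frac{\rd t}t<\infty\qquad\text{for every }R>1,
\end{equation}
where $Z_R=\min(\max(Z,1/R),R)$, $Z=\tilde\rho_t^{\,q-1}-c_0|y|^2$ and $\tilde\rho_t(y)=t^{Nb}\rho_t(t^by)$.

\smallskip\noindent\textit{Step 4. Conclusion.} By~\eqref{Lp}, \eqref{fisher} and a diagonal argument, there are times $t_n\to\infty$, outside the exceptional null sets, such that $\tilde\ell_{t_n}$ is bounded in $L^p$ and $\nabla Z_R(t_n)\to0$ in $L^2(B_R)$ for every $R$. By Poincar\'e's inequality, a subsequence of $Z_+(t_n)$ converges a.e.\ to a constant $L\in[0,\infty]$. The value $L=0$ is excluded by Fatou's lemma, because $|y|^{-2/(1-q)}$ is not integrable at the origin. So $\tilde\rho_{t_n}\to U_L(1)$ almost everywhere. The same holds for $\tilde\ell_{t_n}$, since the truncation only affects values of $\tilde\rho_{t_n}$ above $k_0t_n^{Nb}$.

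The functions $\tilde\ell_{t_n}$ are bounded in $L^p$, and they are tight by~\eqref{tight}. Hence $\|\ell_{t_n}-U_L(t_n)\|\to0$. By~\eqref{split} and conservation of mass, $U_L$ has mass $1-M_\infty$, so $U_L=U$.

Since $\rho_{t_n}\geq\ell_{t_n}$, inequality~\eqref{mono} with $t'=t_n$ shows that $\|(U(t)\,\rd x-\mu_t^\circ)_+\|\to0$ as $t\to\infty$. (For $L=\infty$ this is trivial.) The mass of $\mu_t^\circ$ converges to that of $U$, so $\|U(t)\,\rd x-\mu_t^\circ\|\to0$. This proves part (c).\qed

\section{Discussion}\label{sec:discussion}

Within the range~\eqref{H}, we have determined when~\eqref{FP} creates Dirac masses in finite time, when they survive, and what the solution then looks like at large times. Finite-time concentration occurs only where the free energy is unbounded below, so its mechanism differs from the one found for minimizers in~\cite{CDFL}. In particular it occurs in dimension two, where minimizers never have atoms, although it is always transient there.

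Several questions remain open. We have not shown that limit solutions are unique, or that they agree with the limits of the minimizing movement scheme for the free energy. For $q<q_c$, we do not know whether the condensed part $\mu_t-\rho_t\,\rd x$ is purely atomic, or even singular, at intermediate times. Theorems~\ref{thm:smooth} and~\ref{thm:long} and estimate~\eqref{split} only show that it eventually vanishes or becomes asymptotically a single atom. We have not identified the profile of the dispersing part when $q=1-2/N$. The case $N=1$ and the range $\lambda\geq2$, $q\leq N/(N+\lambda)$ are not treated here.

\section*{Appendix: Proof of Lemma~\ref{lem:kernel}}

We first prove that, for a small fixed $\delta>0$ and all $\Lambda\in[2,\infty]$,
\begin{equation}\label{pointwise}
\Gamma(x,y)\geq\Pi(x,y)+\Pi(y,x)-C\Lambda^{-3e},
\end{equation}
where
$$\Pi(x,y)=c\big(g(x)+w(x)|x-y|^\lambda\big)\one_{|y|\leq\delta}-Cg(x)\big(\one_{\delta<|y|<\Lambda}+\Lambda^{-e}\big).$$
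The number $\delta$ is fixed in Case 1, and the later constants depend on it. By symmetry we may assume that $|y|\leq|x|$. When $|x|\geq\delta$ and $|y|\leq|x|/2$, we use
\begin{equation}\label{far}
\begin{gathered}
\Gamma=X(x)\cdot K(x-y)+X(x)\cdot K_1(y)+X(y)\cdot\big(K_1(x)-K(x-y)\big),\\
|K_1(x)-K(x-y)|\leq C\one_{|x|\leq1}+C|y||x|^{\lambda-2}.
\end{gathered}
\end{equation}
When $|x|/2\leq|y|\leq|x|$, we can join $x$ and $y$ outside $B_{|y|}$ by a path of length at most $C|x-y|$. Since $|DX|\leq Cw$, this gives $|X(x)-X(y)|\leq Cw(y)|x-y|$, and therefore
\begin{equation}\label{near}
|\Gamma|\leq Cw(y)|y|^\lambda.
\end{equation}

\noindent\textit{Case 1: $|y|\leq\delta$ and $|x|\leq2\delta$.} As $DX(0)$ is the identity, the first term of $\Gamma$ is at least $\frac12|x-y|^\lambda$ for small $\delta$. The other two terms add up to
$$\tfrac12\big(w(x)+w(y)\big)\big(|x|^2+|y|^2-|x-y|^2\big).$$
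Since $\lambda<2$, we get $\Gamma\geq\frac14(|x-y|^\lambda+|x|^2+|y|^2)$ for small $\delta$.

\smallskip\noindent\textit{Case 2: $|y|\leq\delta$ and $2\delta<|x|<\Lambda$.} The first term in~\eqref{far} is at least $cw(x)|x|^\lambda$, which dominates $g(x)+w(x)|x-y|^\lambda$. The other two terms are bounded by
$$C|y|\big(w(x)|x|+\one_{|x|\leq1}\big)+C|y|^2\leq C|y|\,g(x)^{1/2}+C|y|^2.$$
As $|y|^2\leq Cg(y)$, Young's inequality gives $\Gamma\geq c\big(g(x)+w(x)|x-y|^\lambda\big)-Cg(y)$.

\smallskip\noindent\textit{Case 3: $\delta<|y|\leq|x|<\Lambda$.} Here $w(x)|x|\leq Cw(y)|y|$, $w(x)|x|^\lambda\leq Cg(y)$ and $|K_1(y)|\leq|y|^{\lambda-1}$. So~\eqref{far} and~\eqref{near} give $|\Gamma|\leq Cg(y)$.

\smallskip\noindent\textit{Case 4: $|x|\geq\Lambda$.} By~\eqref{far} and~\eqref{near}, followed by~\eqref{W} with $\Theta=\Lambda^e$,
$$|\Gamma|\leq C|x|^{-2N}+C|x|^{-2e}|y|^2w(y)\leq C\Lambda^{-e}g(y)+C\Lambda^{-3e}.$$
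The positive term of $\Pi(x,y)$ is at most $C\Lambda^{-2N}\leq C\Lambda^{-3e}$.

\smallskip
This proves~\eqref{pointwise}. Since $\Gamma$ is continuous, Case 4 with $\Lambda=2$ also shows that $\Gamma$ is bounded.

Under the assumptions of the lemma,
$$\int_{B_\Lambda}(1-G)\,\rd\hat h\leq m-\int G\,\rd\hat h+\Lambda^{-2N}\leq2\eta_1m.$$
Hence $\hat h(\{\delta<|y|<\Lambda\})\leq C\eta_1m$, and $\hat h(\bar B_\delta)\geq m/2$ for small $\eta_1$. We integrate~\eqref{pointwise} against $\hat h\otimes\hat h$. The negative terms containing $g$ contribute at most $C\eta_1m\int g\,\rd\hat h$. For small $\eta_1$ they are absorbed by the positive ones, and the lemma follows.\qed

\end{document}
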